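\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{cl}{Claim}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\pf}{\medskip\noindent{\bf Proof.} }
\newcommand{\fin}{\hfill$\diamondsuit$\medskip}

\begin{document}

\title[Generic blow-up for the Plateau flow]{Quantification and generic finite time blow-up for the Plateau flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Plateau flow, whose stationary points are the harmonic maps with free boundary, blows up in finite time for an open and dense set of targets of dimension at least two, and for every ellipsoid of dimension at least two which is not a round sphere. The method also gives finite time blow-up of the harmonic map heat flow for a dense set of metrics on any closed non-aspherical manifold of dimension at least three.
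\end{abstract}

\maketitle

Let $(M,g)$ be a compact connected Riemannian surface with nonempty boundary, and let $N\subset\R^m$ be a smooth closed connected submanifold of positive dimension. We identify a map $u:\partial M\to N$ with its harmonic extension to $M$. We write $\Lambda u=\partial_\nu u$ and denote by $P_q$ the orthogonal projection on $T_qN$. The energy and the tension of $u$ are
$$E(u)=\int_M|\nabla u|^2\,dv_g=\int_{\partial M}u\cdot\Lambda u\,d\sigma_g,\qquad \tau(u)=P_u\Lambda u .$$
The map $u$ is harmonic with free boundary if $\tau(u)=0$. The corresponding gradient flow
\begin{equation}\label{flow}
\partial_tu=-\tau(u)\quad\hbox{on }\partial M
\end{equation}
is the Plateau flow, also called the half-harmonic map heat flow when $M$ is the unit disc $\D$. Smooth initial data give a unique maximal smooth solution. We say that it \emph{blows up} if its time of existence is finite.

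We prove that blow-up is the rule:

\begin{theo}\label{tgen}
Among the smooth embeddings in $\R^m$ of a closed connected manifold of dimension at least $2$, there is a $\mathcal C^\infty$-open and dense set of targets $N$ with the following property. On every surface $(M,g)$, some smooth solution of \eqref{flow} blows up in finite time.
\end{theo}

Singularities already occur for the simplest deformations of the ball:

\begin{theo}\label{tell}
Let $N\subset\R^m$, $m\ge3$, be an ellipsoid which is not a round sphere. Then some smooth solution of \eqref{flow} on $\D$ blows up in finite time.
\end{theo}

The flow \eqref{flow} was studied by Wettstein \cite{We} and Struwe \cite{St2}, and on general surfaces, coupled with a flow of metrics, by Rupflin--Struwe--Wright \cite{RSW}. They construct weak solutions which are smooth up to finitely many bubbling singularities. Struwe \cite{St2} asked whether these singularities can occur. Sire--Wei--Zheng \cite{SWZ} constructed blow-up in infinite time for $N=\S^1$ and conjectured that there is none in finite time. The question is still recorded as open in \cite{Num}. The singular solutions of \cite{SWZ2} concern a different equation, which is parabolic inside $M$. Theorems \ref{tgen} and \ref{tell} answer Struwe's question and show that global regularity can only hold for exceptional targets, as soon as $\dim N\geq2$. They say nothing about curves or round spheres.

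\medskip Both theorems follow from a geometric criterion. By a \emph{disc} we mean a nonconstant smooth harmonic map with free boundary $\omega:(\D,\partial\D)\to(\R^m,N)$. Discs are conformal, hence are branched minimal surfaces. A \emph{sweepout} is a continuous map $z\mapsto F_z$ from a compact manifold $Z$, possibly a point, to $\mathcal C^{3/4}(\partial\D,N)$, such that
\begin{itemize}
\item the map $z\mapsto F_z(1)$ is null-homotopic,
\item $F:Z\times\partial\D\to N$ is not homotopic to a family of constant loops.
\end{itemize}
With energies computed on $\D$, we set
$$W(N)=\inf_F\max_{z}E(F_z).$$
We shall see that $0<W(N)<+\infty$. A point $p\in N$ is \emph{covered} if there are discs $\omega^1,\dots,\omega^l$ with
$$\sum_{i=1}^lE(\omega^i)=W(N)\quad\hbox{and}\quad p\in\omega^1(\partial\D).$$

\begin{theo}\label{tcrit}
Assume that $p\in N$ is not covered. For every $(M,g)$ and all $T,\delta>0$, there is a smooth map $u_0:\partial M\to N$, equal to $p$ outside an arc of length $\delta$ and with $E(u_0)\le W(N)+\delta$, whose flow blows up before time $T$.
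\end{theo}

The argument is not tied to free boundaries. For the harmonic map heat flow of surfaces, blow-up was discovered by Chang--Ding--Ye \cite{CDY} for the round two-sphere, and it cannot occur if the target contains no harmonic sphere \cite{St1}. We obtain the following partial converse.

\begin{theo}\label{thmf}
Let $N$ be a closed connected manifold of dimension at least $3$ with $\pi_k(N)\ne0$ for some $k\ge2$. Every conformal class on $N$ contains a $\mathcal C^\infty$-dense set of metrics $h$ for which some smooth solution of the harmonic map heat flow $\S^2\to(N,h)$ blows up in finite time.
\end{theo}

The proof of Theorem \ref{tcrit} goes as follows. We concentrate an almost optimal sweepout near one point of $\partial M$ and connect it to $p$ by a long neck. If the flow stays smooth, topology prevents one member of the family from losing energy. This member hardly moves in $L^2$, and at some time it is almost harmonic. But almost harmonic maps have no necks, so that a bubble must pass through $p$.

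The use of the no-neck property as an obstruction to global existence goes back to Qing \cite{Q}, Topping \cite{To} and Chen--Li \cite{CL}, for special targets or homotopy classes. Min-max constructions of spheres and discs are due to Sacks--Uhlenbeck \cite{SU} and Fraser \cite{Fr}. Differentiating a width along a finite-dimensional family of perturbations is an idea of Marques--Neves--Song \cite{MNS}.

We need a quantification result in the spirit of Laurain--Petrides \cite{LP}, who treat harmonic maps with free boundary in the ball. Jost--Liu--Zhu \cite{JLZ} allow general targets and a tension in $L^2(M)$. Here the tension lives on $\partial M$, and the error term in the Pohozaev identity is no longer controlled by the energy. We estimate it by induction on the energy, as Wang--Wei--Zhang \cite{WWZ} do for interior tensions in $L^p$.

\medskip Section \ref{s1} contains this quantification result, see Claim \ref{quant}. Theorem \ref{tcrit} is proved in Section \ref{s2}, Theorems \ref{tgen} and \ref{thmf} in Section \ref{s3}, and Theorem \ref{tell} in Section \ref{s4}.

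\section{Quantification results}\label{s1}

We recall some standard facts. In arclength, $\Lambda$ differs by a smoothing operator from the direct sum of the operators $|\partial_s|$ on the boundary circles, see \cite{GPPS}. We have
\begin{equation}\label{kernel}
\Lambda u(x)={\rm p.v.}\!\int K(x,y)(u(x)-u(y))\,dy,\qquad E(u)=\frac12\iint K(x,y)|u(x)-u(y)|^2,
\end{equation}
with $K$ symmetric and $0\le K\le Cd(x,y)^{-2}$. Hence $E(f\circ u)\le{\rm Lip}(f)^2E(u)$. Weakly harmonic maps with free boundary and finite energy are smooth \cite{Sch,DP}. Since points have zero capacity, their isolated singularities are removable. Finally, with $P^\perp=I-P$,
\begin{equation}\label{normal}
|P_q^\perp(q-q')|\le C|q-q'|^2\quad\hbox{for }q,q'\in N .
\end{equation}
All constants in this section are uniform along a smoothly convergent sequence of targets.

We work in a conformal chart at the boundary. For $x\in\R$, $B_r(x)$ is the upper half-disc of center $x$ and radius $r$, and $I_r(x)$ is its diameter. We omit $x$ when $x=0$. The map $u$ is harmonic, smooth up to $\R$, and sends $\R$ to $N$. We set $\mu=|\nabla u|^2dz$ and $\tau=P_u\partial_\nu u$.

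The first claim is a local version of \cite[Proposition 3.1]{St2}.

\begin{cl}\label{epsreg}
There are $\eps_0,C>0$ such that, if $\mu(B_2)\le\eps_0$, then
$$\|\nabla u\|_{L^2(I_1)}+\|\nabla u\|_{H^{1/2}(B_1)}\le C\left(\|\tau\|_{L^2(I_2)}+\|\nabla u\|_{L^2(B_2)}\right).$$
\end{cl}

\pf Let $a=\|\nabla u\|_{L^2(B_2)}$ and let $\bar u$ be the mean of $u$ on $B_2$. Set $w=\psi(u-\bar u)$ on $\R$, where $\psi\in\mathcal C_c^\infty(I_2)$ equals $1$ on $I_{7/4}$. Then $\|w\|_{H^{1/2}}\le Ca$. The difference between $u-\bar u$ and the Poisson extension of $w$ vanishes on $I_{7/4}$. By odd reflection, $\partial_\nu u=|\partial_x|w+O(a)$ on $I_{3/2}$. With \eqref{normal}, we get on $I_{3/2}$
$$\big||\partial_x|w\big|\le|\tau|+C(e+|w|+a),\qquad e(x)=\int_{I_{7/4}}\frac{|u(x)-u(y)|^2}{(x-y)^2}\,dy .$$
Let $\varphi\in\mathcal C_c^\infty(I_{3/2},[0,1])$ equal $1$ on $I_{5/4}$. For $y\in I_{7/4}$ we have
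$$\varphi(x)|u(x)-u(y)|\le|(\varphi w)(x)-(\varphi w)(y)|+|\varphi(x)-\varphi(y)||w(y)| .$$
Hardy's inequality then gives $\varphi\sqrt e\le C(\|(\varphi w)'\|_{L^2}+a)$. Since $\int_{I_{3/2}}e\le Ca^2$, it follows that $\|\varphi e\|_{L^2}\le Ca(\|(\varphi w)'\|_{L^2}+a)$. The commutator $[|\partial_x|,\varphi]$ is bounded on $L^2$, so that
$$\|(\varphi w)'\|_{L^2}\le C\left(\|\tau\|_{L^2(I_2)}+a\right)+Ca\|(\varphi w)'\|_{L^2}.$$
We absorb the last term and conclude by the linear estimates for the Dirichlet problem.
\fin

If $Y=(Y_1,Y_2)$ is a compactly supported vector field tangent to $\R$, integration by parts gives the Pohozaev identity
\begin{equation}\label{poh}
\int_\R Y_1\,\tau\cdot u_x\,dx=\int\Big(\partial_iu\cdot\partial_ju-\frac12|\nabla u|^2\delta_{ij}\Big)\partial_iY_j\,dz .
\end{equation}
The last integrand vanishes where $Y(z)=z-x$. We fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,2]$ and to $0$ on $[3,+\infty)$, and set
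\begin{equation}\label{defH}
H(x,d)=-2\int_\R\chi\Big(\frac{|y-x|}d\Big)(y-x)\,\tau\cdot u_y\,dy .
\end{equation}
In the coordinates $z=x+e^{s+i\theta}$, identity \eqref{poh} shows that $H(x,d)$ is a weighted average of $\int_0^\pi(|u_s|^2-|u_\theta|^2)\,d\theta$ over $\ln 2d<s<\ln 3d$.

In the next two claims, all radii are at most $1$, and
$$\|\tau\|_{L^2}\le1,\qquad \int d\mu\le E_0 .$$

\begin{cl}\label{neck}
There are $0<\eps<\eps_0/3$ and $C>0$ with the following property. Assume that $\mu(B_R(x)\setminus B_\rho(x))\le\eps$, and set $a(r)=\mu(B_{er}(x)\setminus B_{r/e}(x))^{1/2}$. Then, for $e\rho\le r\le R/e$,
$$a(r)\le C\left(\Big(\frac\rho r\Big)^{3/4}+\Big(\frac rR\Big)^{3/4}+r^{1/4}+|H(x,\rho)|^{1/2}\right).$$
\end{cl}

\pf We use the coordinates $(s,\theta)$, write $\alpha(s)=a(e^s)$, and denote by $\hat\tau$ the tension in these coordinates.

\medskip{\bf Step 1 :} \emph{There are $L,\eps,C$ such that, if the energy on $\{|s-t|\le L+1\}$ is at most $\eps$, then}
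\begin{equation}\label{three}
\alpha(t)\le\frac12e^{-3L/4}\max_{|s-t|\le L}\alpha(s)+C\left(\|\hat\tau\|_{L^2(|s-t|\le L+1)}+|H(x,e^t)|^{1/2}\right).
\end{equation}

Fix a large $L$, translate so that $t=0$, and assume that \eqref{three} fails for maps $u_k$ with $\eps_k\to0$ and $C_k\to+\infty$. Let $A_k=\max_{|s|\le L}\alpha_k(s)$ and $q_k=u_k(0,0)\to q$. By Claim \ref{epsreg}, a subsequence of $(u_k-q_k)/A_k$ converges to a harmonic map $V$, locally uniformly and in $H^1_{loc}$ on $\{|s|<L+1\}$. For $\theta\in\{0,\pi\}$ we have $P_q\partial_\theta V=0$ and, by \eqref{normal}, $P_q^\perp V=0$. Thus each component of $V$, in a basis adapted to $T_qN$, has the form
$$c+bs+\sum_{j\ge1}(\beta_je^{js}+\gamma_je^{-js})\cos j\theta\quad\hbox{or}\quad\sum_{j\ge1}(\beta_je^{js}+\gamma_je^{-js})\sin j\theta .$$
We gather these coefficients into vectors. Since $\alpha_V(\pm L)\le1$, we have $\sum j^2(|\beta_j|^2+|\gamma_j|^2)e^{2jL}\le C$. Since $H$ vanishes in the limit, $|b|^2=2\sum j^2\beta_j\cdot\gamma_j$. Hence $\alpha_V(0)\le C_0e^{-L}$, with $C_0$ independent of $L$. For large $L$ this contradicts $\alpha_V(0)\ge\frac12e^{-3L/4}$.

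\medskip{\bf Step 2 :} \emph{Iteration.}

The norm of $\hat\tau$ in \eqref{three} is at most $Ce^{t/2}$. By Claim \ref{epsreg}, $\|u_y\|_{L^2(I_{2r}(x)\setminus I_r(x))}\le Cr^{-1/2}$ in the neck. Summing over dyadic intervals in \eqref{defH}, we get $|H(x,r)-H(x,\rho)|\le Cr^{1/2}$ for $\rho\le r\le R/10$.

Fix $t$, and let $s_0$ maximize $e^{-3|s-t|/4}\alpha(s)$ on $[\ln\rho+1,\ln R-1]$. If $s_0$ is within $L+2$ of an endpoint, the bound $\alpha(s_0)\le1$ gives the claim. Otherwise, $\alpha\le e^{3L/4}\alpha(s_0)$ on $[s_0-L,s_0+L]$, and \eqref{three} at $s_0$ yields
$$\alpha(s_0)\le C\left(e^{s_0/4}+|H(x,\rho)|^{1/2}\right).$$
Since $\alpha(t)\le e^{-3|s_0-t|/4}\alpha(s_0)$, the claim follows.
\fin

We now estimate $H$. The difficulty is that $u_y$ may be very large in $L^2$ near small bubbles.

\begin{cl}\label{hopf}
There are $c,C>0$, depending on $E_0$, such that
$$\mu(B_{4d}(x)\setminus B_d(x))\le\eps\quad\Longrightarrow\quad|H(x,d)|\le Cd^{c}.$$
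\end{cl}

\pf We prove the estimate by induction on $n\ge1$, with constants $c_n,C_n$, under the additional assumption
\begin{equation}\label{hyp}
\mu(B_{d/2}(y))\le n\eps\quad\hbox{for all }y\in I_{3d}(x).
\end{equation}
This assumption is empty for $n\ge E_0/\eps$. Since $|H|\le CE_0$, we may take $d$ small.

Set $s=d^{5/4}$ and call $y\in I_{3d}(x)$ \emph{bad} if $\mu(B_s(y))\ge2\eps$. Bad points satisfy $|y-x|\le d+s$. Claim \ref{epsreg} at scale $s$ and a covering argument give
\begin{equation}\label{good}
\|u_y\|_{L^2(G)}\le Cs^{-1/2},
\end{equation}
where $G$ is the set of points of $I_{3d}(x)$ which are not bad. If $n=1$, there is no bad point, and $|H|\le Cds^{-1/2}=Cd^{3/8}$.

Let $n\ge2$. Take a maximal family of bad points $y_i$ with disjoint half-discs $B_s(y_i)$. It has at most $E_0/\eps$ elements. For $\eta>0$, set
$$\rho'=d^{1+3\eta},\qquad r=d^{1+\eta},\qquad R=d^{1+\eta/10}.$$
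As $\eta$ runs through the numbers $100^{-j}\min(c_{n-1}/2,1/20)$, $j\geq0$, the intervals $[\rho',R]$ are disjoint. Hence, for some $j\le(E_0/\eps)^2+1$,
$$\mu(B_R(y_i)\setminus B_{\rho'}(y_i))\le\eps\quad\hbox{for all }i .$$
We fix this $\eta$. Two points $y_i$ are then at distance at most $\rho'+s$ or at least $R-s$. After discarding some of them, we may assume that they are $R/2$-separated and that every bad point is within $2\rho'$ of one of them.

For each $i$, let $B_{\rho_i}(x_i)$ be a half-disc of smallest radius such that
$$\mu(B_R(y_i)\setminus B_{\rho_i}(x_i))\le\eps .$$
Then $0<\rho_i\le\rho'$. This half-disc meets $B_s(y_i)$, so that $|x_i-y_i|\le2\rho'$. By minimality and \eqref{hyp}, a half-disc of radius $\rho_i/2$ contained in $B_R(y_i)$ has energy at most $\mu(B_R(y_i))-\eps\le(n-1)\eps$. The induction hypothesis therefore applies to $(x_i,\rho_i)$ and gives $|H(x_i,\rho_i)|\le Cd^{c_{n-1}}$. Claim \ref{neck}, between the radii $\rho_i$ and $R/2$, yields
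$$\mu(B_{3r}(x_i)\setminus B_{2r}(x_i))\le C\left(d^{3\eta}+d^{27\eta/20}+d^{1/2}+d^{c_{n-1}}\right)\le Cd^{4\eta/3}.$$

Let $\chi_i(z)=\chi(|z-x_i|/r)$. We split the cut-off function in \eqref{defH} into $\sum\chi_i$ and a remainder, which vanishes at the bad points. By \eqref{good}, the remainder contributes at most $Cd^{3/8}$. By \eqref{poh} with $Y=\chi_i(z)(z-x)$, the contribution of $\chi_i$ is at most
$$C\,\frac dr\,\mu(B_{3r}(x_i)\setminus B_{2r}(x_i))\le Cd^{\eta/3}.$$
Since $\eta$ belongs to a fixed finite set, this completes the induction.
\fin

\begin{cl}\label{quant}
Let $N_k\to N$ smoothly. Let $u_k:\partial M\to N_k$ be smooth maps with bounded energy and $\|\tau(u_k)\|_{L^2}\to0$. Up to a subsequence, $u_k$ converges weakly to a harmonic map with free boundary $u_\infty$, and there are discs $\omega^1,\dots,\omega^l$, $l\ge0$, which are weak limits of rescalings of $u_k$, such that
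$$E(u_k)\to E(u_\infty)+\sum_iE(\omega^i),\qquad u_k(\partial M)\to u_\infty(\partial M)\cup\bigcup_i\omega^i(\partial\D),$$
the second convergence being in the Hausdorff distance.
\end{cl}

\pf Let $\mu$ be the limit of the energy measures $\mu_k$. By Claim \ref{epsreg} and interior estimates, $u_k$ converges uniformly and strongly in $H^1$ away from finitely many boundary points, each of mass at least $2\eps$. The singularities of the limit are removable.

Let $0$ be one of these points, of mass $\mathfrak m$. Choose $R$ so small that $\mu(\overline{B_R}\setminus\{0\})<\eps/2$. Let $B_{\rho_k}(x_k)$ be a half-disc of smallest radius with $\mu_k(B_R\setminus B_{\rho_k}(x_k))\le\eps$. Then $\rho_k\to0$ and $x_k\to0$. Claims \ref{neck} and \ref{hopf} give, around $x_k$,
$$a_k(r)\le C\left((\rho_k/r)^{3/4}+(r/R)^{3/4}+r^{1/4}+\rho_k^{c/2}\right).$$
We sum over dyadic radii, using Claim \ref{epsreg} for the oscillation and the fact that $\rho_k^{c/2}\ln\rho_k\to0$. We find that the energy and the oscillation of $u_k$ on $B_{R/J}(x_k)\setminus B_{J\rho_k}(x_k)$ tend to $0$ when $k\to+\infty$ and then $J\to+\infty$.

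Away from finitely many points, $u_k(x_k+\rho_k\,\cdot)$ converges to a finite energy harmonic map with free boundary on the half-plane. After a conformal change of variables, this limit is a disc or a constant. By the neck estimate, its value at infinity is $u_\infty(0)$. By the minimality of $\rho_k$, each new concentration point has mass at most $\mathfrak m-\eps/2$. We repeat the argument at these points, and the process ends after finitely many steps. Neither energy nor oscillation is lost in the necks. A constant limit adds no energy and no new point to the image.
\fin

We end with three properties of discs. By conformality, \eqref{kernel} and \eqref{normal},
\begin{equation}\label{length}
{\rm length}(\omega|_{\partial\D})=\int_{\partial\D}|\Lambda\omega|\le CE(\omega).
\end{equation}
Writing $E(\omega)=\int(\omega-\omega(1))\cdot\Lambda\omega$, we deduce that
\begin{equation}\label{diam}
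{\rm diam}\,\omega(\partial\D)\ge1/C .
\end{equation}
By Claim \ref{epsreg}, the energy of discs is therefore bounded below. The constants here are uniform in a $\mathcal C^2$-neighbourhood of $N$.

\section{The blow-up phenomenon}\label{s2}

We prove Theorem \ref{tcrit}, writing $W=W(N)$.

\medskip{\bf Step 1 : The flow depends continuously on its data.}

Let $\pi$ be a smooth compactly supported map which is the nearest point projection near $N$. Consider the semilinear equation $\partial_tu+\Lambda u=\mathcal N(u)$, where
\begin{align*}
\mathcal N(u)(x)&=\big(\Lambda(\pi\circ u)-d\pi(u)\Lambda u\big)(x)\\
&=-\int K(x,y)\big[\pi(u(y))-\pi(u(x))-d\pi(u(x))(u(y)-u(x))\big]\,dy .
\end{align*}
The bracket is quadratic in $u(y)-u(x)$. Hence $\mathcal N$ is locally Lipschitz from $\mathcal C^{3/4}$ to $\mathcal C^0$. Moreover $\|e^{-t\Lambda}\|_{\mathcal C^0\to\mathcal C^{3/4}}\le Ct^{-3/4}$ for $t\le1$. The contraction principle gives a unique maximal solution, depending continuously in $\mathcal C^{3/4}$ on the data. As $\mathcal N$ maps $\mathcal C^s$ to $\mathcal C^{s'}$ for $s>1/2$ and $s'<\min(s,2s-1)$, Duhamel's formula shows that smooth data give smooth solutions.

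While $u$ is close to $N$, the normal vector $\xi=u-\pi(u)$ solves $\partial_t\xi+\Lambda\xi=-d\pi(u)\mathcal N(u)$. The right-hand side is orthogonal to $\xi$, so $\|\xi\|_{L^2}$ is nonincreasing. Thus data with values in $N$ give solutions with values in $N$, and for these the equation is \eqref{flow}. They satisfy
\begin{equation}\label{diss}
\frac d{dt}E(u)=-2\|\partial_tu\|_{L^2}^2 .
\end{equation}

\medskip{\bf Step 2 : $0<W<+\infty$.}

Since $N$ is not contractible, $\pi_k(N)\ne0$ for some $k\ge1$. If $k=1$, a noncontractible loop is a sweepout. If $k\ge2$, a nonzero class gives a family of based loops parametrized by $\S^{k-1}$. It remains nontrivial in the free loop space, because the evaluation fibration has a section. If it were homotopic to a family of constant loops, evaluation at $1$ would show that this family is null-homotopic. So it is a sweepout, and $W<+\infty$.

By the Poincar\'e inequality and conformal invariance, the harmonic extension of a loop $u$ stays within $CE(u)^{1/2}$ of $N$. For a family of small energy, the loops $\zeta\mapsto\pi(F_z(r\zeta))$, $0\le r\le1$, thus give a homotopy to constant loops. Hence $W>0$.

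\medskip{\bf Step 3 : Concentrating a sweepout.}

\emph{For any $p\in N$, there are smooth sweepouts $F^k$ with $\max_zE(F^k_z)\to W$, which are equal to $p$ outside arcs whose lengths tend to $0$.}

Start from an almost optimal sweepout $F$. Mollifying and projecting on $N$, we may assume that it is smooth, since the energy is continuous on $\mathcal C^{2/3}$. We modify it three times within its homotopy class, using that $E^{1/2}$ is a seminorm.

First we replace $F_z$ by $F_z\circ\psi$. Here $\psi$ is a smooth $3$-Lipschitz self-map of the circle which collapses a small arc $J\ni1$ to the point $1$, and is the identity outside an arc of length $r$. The difference has energy $O(r^2)$, uniformly in $z$.

Next, let $h:Z\times[0,1]\to N$ be a smooth homotopy from $F_z(1)$ to $p$. Since points have zero capacity, there is $\beta\in\mathcal C_c^\infty(J,[0,1])$, equal to $1$ near $1$, with arbitrarily small energy. We replace $F_z$ on $J$ by $h(z,\beta)$. The difference has energy at most ${\rm Lip}(h)^2E(\beta)$.

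All the loops are now equal to $p$ on a fixed neighbourhood of $1$. We finally compose them with a M\"obius transformation, so that the complement of this neighbourhood becomes an arbitrarily small arc around $-1$. The energy is unchanged.

\medskip{\bf Step 4 : An almost harmonic member of the family.}

Identify $\partial\D$, by a homothety, with a component $\Gamma$ of $\partial M$. Extend $F^k_z$ by $p$ to the other components. Let $E_{\Gamma'}$ be the energy on $\D$ of the restriction to a component $\Gamma'$. Since $\Lambda-|\partial_s|$ is smoothing, symmetric and kills constants,
\begin{equation}\label{compare}
\Big|E(u)-\sum_{\Gamma'}E_{\Gamma'}(u)\Big|\le C_M\|u-p\|_{L^2}^2 .
\end{equation}
In particular $\max_zE(F^k_z)\to W$ on $M$ as well. We may assume that $C_MT\le1/2$.

Suppose that Theorem \ref{tcrit} fails. For large $k$, the solutions $u^k_z$ starting from $F_z^k$ are all smooth on $[0,T]$. By Step 1, the restrictions of $u^k_z(T)$ to $\Gamma$ form a sweepout. So there is $z_k$ such that $v_k=u^k_{z_k}$ satisfies $E_\Gamma(v_k(T))\ge W$. Let $D_k=E(v_k(0))-E(v_k(T))$. By \eqref{diss},
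$$\|v_k(t)-p\|_{L^2}^2\le o(1)+TD_k\quad\hbox{for }0\le t\le T .$$
Then \eqref{compare} gives $D_k\le o(1)+C_MTD_k$, so that $D_k\to0$. By \eqref{diss} again, there are times $t_k\in[0,T]$ such that $u_k=v_k(t_k)$ satisfies
\begin{equation}\label{PS}
E(u_k)\to W,\qquad\|\tau(u_k)\|_{L^2}\to0,\qquad\|u_k-p\|_{L^2}\to0 .
\end{equation}

\medskip{\bf Step 5 : Conclusion.}

We apply Claim \ref{quant}, with $u_\infty=p$. We obtain discs of total energy $W>0$. The image of each component of $\partial M$ is connected, and its limit contains $p$. Hence the set $\{p\}\cup\bigcup_i\omega^i(\partial\D)$ is connected, and $p$ lies on one of the curves $\omega^i(\partial\D)$. Thus $p$ is covered, a contradiction.
\fin

\section{Generic targets}\label{s3}

The width is only a Lipschitz function of the target. We therefore need the following variant of Sard's theorem.

\begin{cl}\label{sard}
Let $f(s,x)$ be smooth on an open subset of $\R\times\R^d$, and let $w(s)$ be locally Lipschitz. For almost every $s$, each $x$ with $\nabla_xf(s,x)=0$ and $f(s,x)=w(s)$ satisfies $\partial_sf(s,x)=w'(s)$.
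\end{cl}

\pf We argue by induction on $d$. If $d=0$, the derivative of $f-w$ vanishes almost everywhere on its zero set.

Let $d\ge1$. Consider first the points where $\nabla_xf=0$ but some higher derivative of $f$ in $x$ is nonzero. At such a point, some derivative $G$ of $f$ in $x$ satisfies $G=0$ and $\partial_{x_i}G\ne0$ for some $i$. These points are thus contained in countably many smooth graphs $x_i=\xi(s,x')$. Restricting $f$ to such a graph preserves the critical points and the value of $\partial_sf$ there, so the induction hypothesis applies.

It remains to treat the points of a compact box where all derivatives in $x$ vanish and $f=w$. Fix small $\eta,h>0$. Consider those for which $|\partial_sf(s,x)-w'(s)|\ge2\eta$ and
$$|w(s')-w(s)-w'(s)(s'-s)|\le\eta|s'-s|\quad\hbox{for }|s'-s|\le h .$$
For two of them with $|s-s'|\le h$ and $|x-x'|\le\delta$, Taylor's formula gives
$$w(s')-w(s)=f(s',x')-f(s,x)=\partial_sf(s,x)(s'-s)+O(|s-s'|^2+\delta^{d+1}).$$
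If $h$ is small compared with $\eta$, it follows that $|s-s'|\le C\delta^{d+1}/\eta$. Covering the box by $O(h^{-1}\delta^{-d})$ pieces, we see that the corresponding set of $s$ has measure $O(\delta)$ for every $\delta$. A countable union over $\eta$, $h$ and the boxes ends the proof.
\fin

\noindent{\bf Proof of Theorem \ref{tgen}.} By Theorem \ref{tcrit}, it suffices to show that the embeddings having a point which is not covered form an open and dense set. By \eqref{kernel}, $W$ is locally Lipschitz for the $\mathcal C^1$ distance between embeddings.

\medskip{\bf Step 1 : Openness.}

Let $N_k\to N$, and assume that all points of $N_k$ are covered. Given $p\in N$, take $p_k\in N_k$ converging to $p$ and discs $\omega_k^1,\dots,\omega_k^l$ covering it. Since their energies are bounded below, we may assume that $l$ is fixed. Claim \ref{quant}, applied to each $\omega_k^i$, gives discs of total energy $W(N)$. The limit of $\omega_k^1(\partial\D)$ is connected and contains $p$. It is the union of at least one boundary of a disc and possibly of one more point. Hence $p$ is covered.

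\medskip{\bf Step 2 : A family of perturbations.}

Let $p_0$ be a point of $N$ farthest from the origin, and $n_0=p_0/|p_0|$. Then $(y-p_0)\cdot n_0\le-|y-p_0|^2/(2|p_0|)$ on $N$. This strict inequality is stable. If $N'$ is $\mathcal C^2$-close to $N$, if $q\in N'$ is close to $p_0$, and if $n$ is a normal vector at $q$ close to $n_0$, then $(y-q)\cdot n\le0$ on $N'$.

Let $\omega$ be a disc for $N'$ with $\omega(\zeta)=q$, $\zeta\in\partial\D$. The harmonic function $n\cdot\omega$ is maximal at $\zeta$, so that $n\cdot\Lambda\omega(\zeta)\ge0$. The vector $\Lambda\omega(\zeta)$ is normal to $N'$. If it is nonzero, we can take $n=P_q^\perp n_0-\kappa\Lambda\omega/|\Lambda\omega|$ for a small fixed $\kappa>0$. We get
\begin{equation}\label{pos}
n_0\cdot\Lambda\omega\ge\kappa|\Lambda\omega|\quad\hbox{wherever $\omega$ is close to $p_0$.}
\end{equation}

Let $r$ be small. Since $\dim N\ge2$, a fixed small neighbourhood of $p_0$ contains $k\ge cr^{-2}$ disjoint geodesic balls of radius $2r$, with centers $p_j$. Let $\varphi_j:N\to[0,1]$ be smooth, supported in the $j$-th ball and equal to $1$ on the concentric ball of radius $r$. For small $s\in\R^k$, we set
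$$\iota_s(y)=y+\sum_js_j\varphi_j(y)n_0,\qquad N_s=\iota_s(N),\qquad E_s(v)=E(\iota_s\circ v).$$
If $\omega=\iota_s\circ v$ is a disc for $N_s$, then
$$m_j(\omega):=\partial_{s_j}E_s(v)=2\int_{\partial\D}\varphi_j(v)\,n_0\cdot\Lambda\omega .$$
By \eqref{pos}, \eqref{length} and \eqref{diam}, there are $c,C>0$ independent of $r$ such that, for $|s|$ small enough depending on $r$,
\begin{equation}\label{mj}
m_j(\omega)\ge0,\qquad\sum_jm_j(\omega)\le CE(\omega),\qquad m_j(\omega)\ge cr\ \hbox{ if }\iota_s(p_j)\in\omega(\partial\D).
\end{equation}
For the last inequality, note that $|\Lambda\omega|$ is the speed of the boundary curve, and that this curve has to leave the ball of radius $r$.

\medskip{\bf Step 3 : Differentiating the width.}

\emph{For almost every small $s$, any family of discs $\omega^1,\dots,\omega^l$ for $N_s$ with total energy $W(N_s)$ satisfies}
\begin{equation}\label{deriv}
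\sum_im_j(\omega^i)=\partial_{s_j}W(N_s)\quad\hbox{for all }j .
\end{equation}

Indeed, in a chart of $H^2(\partial\D,N)$, the $L^2$-gradient of $E_s$ is a smooth map with values in $H^1$. At a critical point, its linearization is self-adjoint and elliptic of order one, hence Fredholm of index zero. The Lyapunov--Schmidt reduction then gives a smooth family $v(s,x)$, with $x$ in a finite-dimensional ball, which contains all nearby critical points of $E_s$. These are critical points in $x$ of $f(s,x)=E_s(v(s,x))$, and at such points $\partial_{s_j}f=m_j$.

By separability, countably many such families contain all the discs for all small $s$. We apply Claim \ref{sard} to each finite sum $f_1(s,x_1)+\dots+f_l(s,x_l)$, with $w(s)=W(N_s)$, on each line parallel to a coordinate axis. The exceptional set is the projection of a Borel set, hence is measurable, and Fubini's theorem gives \eqref{deriv}.

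\medskip{\bf Step 4 : Density.}

Take $s$ as in Step 3, and suppose that all the points $\iota_s(p_j)$ are covered. Using for each $j$ a family of discs which covers $\iota_s(p_j)$, we get from \eqref{mj} and \eqref{deriv} that $\partial_{s_j}W(N_s)\ge cr$. Using now a single one of these families for all $j$, we get
$$c\,r^{-1}\le\sum_j\partial_{s_j}W(N_s)\le CW(N_s).$$
This is impossible if $r$ is small. We fix such an $r$ and let $s\to0$.
\fin

\noindent{\bf Proof of Theorem \ref{thmf}.} We replace loops by $\mathcal C^1$ maps $\S^2\to N$, discs by nonconstant harmonic spheres, and $E$ by the Dirichlet energy. Sweepouts, the width $W(h)$ and covered points are defined as before.

A nonzero class in $\pi_k(N)$ gives a sweepout, parametrized by $\S^{k-2}$, or by a point if $k=2$. We have $W(h)>0$: by the Poincar\'e inequality, the linear heat flow of a map of small energy stays close to an isometrically embedded copy of $N$, and it converges to a constant. The harmonic map heat flow is a semilinear parabolic system, depends continuously on its data in $\mathcal C^1$, and satisfies \eqref{diss}. Step 3 of Section \ref{s2} applies with small discs in place of arcs, and Step 4 applies with $C_M=0$.

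Claim \ref{quant} is replaced by the theorem of Ding--Tian \cite{DT}, Qing--Tian \cite{QT} and Lin--Wang \cite{LW}. It states that, for maps $\S^2\to(N,h)$ with bounded energy and tension bounded in $L^2$, up to a subsequence, the energies converge to the sum of the energies of the weak limit and of finitely many harmonic spheres, and the images converge to the union of their images. Therefore blow-up occurs as soon as one point is not covered.

Given $h$, choose $k\ge cr^{-3}$ disjoint balls of radius $2r$ and functions $\varphi_j$ as above. Set $h_s=(1+\sum s_j\varphi_j)h$. For a harmonic sphere $\omega$ in $(N,h_s)$, we now have
$$m_j(\omega)=\int_{\S^2}\varphi_j(\omega)|d\omega|_h^2\ge0,\qquad\sum_jm_j(\omega)\le CE(\omega).$$
Since $\omega$ is a branched minimal surface, the monotonicity formula gives $m_j(\omega)\ge cr^2$ if $\omega$ passes through $p_j$. The Jacobi operator is elliptic and self-adjoint, so \eqref{deriv} holds for almost every $s$. If all the $p_j$ were covered, we would again get $cr^{-1}\le CW(h_s)$.
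\fin

\section{The case of ellipsoids}\label{s4}

We prove Theorem \ref{tell}. Choose three principal axes of $N$ whose lengths are not all equal. Along the section of $N$ by their span, the normal of $N$ lies in this span. A solution of \eqref{flow} for the section is thus a solution for $N$. We may therefore assume that $m=3$ and
$$N=A\,\S^2,\qquad A={\rm diag}(a,b,c),\qquad a\le b\le c,\quad a<c .$$

\begin{cl}\label{least}
Every disc satisfies $E(\omega)\ge2\pi ab$. In case of equality, $\omega$ lies in the plane $\{x_3=0\}$ if $b<c$, and in a plane containing the $x_1$-axis if $b=c$.
\end{cl}

\pf On $\partial\D$, write $\omega=AG$ with $|G|=1$. The boundary condition reads $\Lambda\omega=\rho A^{-1}G$, and $\rho\ge0$ by the maximum principle. Hence
$$E(\omega)=\int\rho,\qquad\int\rho\,G=0,\qquad|AG'|=\rho|A^{-1}G|,$$
the last identity expressing conformality. Let $B={\rm diag}(a^2,b^2,b^2)$. For a unit vector $v\perp G$,
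\begin{equation}\label{alg}
|Av|^2\ge Bv\cdot v\ge a^2+b^2-BG\cdot G=a^2b^2B^{-1}G\cdot G\ge a^2b^2|A^{-1}G|^2 .
\end{equation}
Thus $\rho\ge ab|G'|$. Since $\int\rho G=0$, the closed curve $G$ lies in no open hemisphere. By the classical lemma used to prove Fenchel's theorem, its length is at least $2\pi$. This gives $E(\omega)\ge2\pi ab$.

If equality holds, then \eqref{alg} is an equality for $v=G'/|G'|$ wherever $G'\ne0$. If $b<c$, its last step forces $G_3=0$, and so $\omega_3\equiv0$. If $a<b=c$, its second step forces $e_1\in{\rm span}(G,G')$. On some arc, $G$ then follows a great circle through $e_1$. If $n$ is normal to the plane of this circle, $n\cdot\omega$ and $n\cdot\Lambda\omega$ both vanish on the arc. By unique continuation, $n\cdot\omega\equiv0$.
\fin

Let $\phi$ be the conformal map from $\D$ onto the section of the solid ellipsoid by $\{x_3=0\}$ such that $\phi(0)=0$ and $\phi(1)=ae_1$. It has energy $2\pi ab$ and satisfies $\phi(\bar\zeta)=\sigma\phi(\zeta)$, where $\sigma$ is the reflection $x_2\mapsto-x_2$. Consider the loops
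$$F_\vartheta=\sin\vartheta\,\phi+c\cos\vartheta\,e_3,\qquad0\le\vartheta\le\pi .$$
We close this family by running backwards through the constant loops $F_\vartheta(1)$. The resulting map $\S^1\times\partial\D\to N$ has degree $\pm1$, and its evaluation at $1$ is null-homotopic in $N\cap\{x_2=0\}$. It is therefore a sweepout, and $W(N)\le2\pi ab$.

Assume that all smooth solutions on $\D$ are global. By Theorem \ref{tcrit}, the point $p=ce_3$ is covered. Claim \ref{least} then implies that $W(N)=2\pi ab$ and that $p$ lies on a disc of energy $2\pi ab$. This is impossible if $b<c$.

If $b=c$, we use the symmetry. The sweepout $F$ is optimal and satisfies $F_z(\bar\zeta)=\sigma F_z(\zeta)$. Step 3 of Section \ref{s2} preserves this relation if $\psi$, $\beta$ and the M\"obius transformation are chosen symmetric and if $h$ takes its values in $N\cap\{x_2=0\}$. The flow preserves it by uniqueness. Step 4 thus gives maps $u_k$ satisfying \eqref{PS} and $u_k(\bar\zeta)=\sigma u_k(\zeta)$.

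By Claims \ref{quant} and \ref{least}, there is exactly one bubble $\omega$. It has energy $2\pi ab$ and passes through $p$, so it lies in $\{x_2=0\}$. Since it carries all the energy, $\tilde u_k=u_k\circ m_k$ converges strongly to $\omega$ in $H^1(\D)$, for suitable M\"obius transformations $m_k$. We have $\tilde u_k\circ r_k=\sigma\tilde u_k$ for some anticonformal involutions $r_k$ of $\D$. These preserve the energy measures of $\tilde u_k$, which do not concentrate. Hence a subsequence of $r_k$ converges to an anticonformal involution $r$, and $\omega\circ r=\sigma\omega=\omega$.

The derivative of $\omega$ normal to the fixed arc of $r$ therefore vanishes. By conformality, $d\omega=0$ along this arc, and the harmonic map $\omega$ is constant. This contradiction ends the proof of Theorem \ref{tell}.
\fin

\begin{thebibliography}{99}
\bibitem{CDY} K.-C. Chang, W.-Y. Ding, R. Ye, Finite-time blow-up of the heat flow of harmonic maps from surfaces, J. Differential Geom. 36 (1992).
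\bibitem{CL} J. Chen, Y. Li, Homotopy classes of harmonic maps of the stratified 2-spheres and applications to geometric flows, Adv. Math. 263 (2014).
\bibitem{DP} F. Da Lio, A. Pigati, Free boundary minimal surfaces: a nonlocal approach, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020).
\bibitem{DT} W. Ding, G. Tian, Energy identity for a class of approximate harmonic maps from surfaces, Comm. Anal. Geom. 3 (1995).
\bibitem{Fr} A. Fraser, On the free boundary variational problem for minimal disks, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GPPS} A. Girouard, L. Parnovski, I. Polterovich, D. Sher, The Steklov spectrum of surfaces: asymptotics and invariants, Math. Proc. Cambridge Philos. Soc. 157 (2014).
\bibitem{JLZ} J. Jost, L. Liu, M. Zhu, The qualitative behavior at the free boundary for approximate harmonic maps from surfaces, Math. Ann. 374 (2019).
\bibitem{LP} P. Laurain, R. Petrides, Regularity and quantification for harmonic maps with free boundary, Adv. Calc. Var. 10 (2017).
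\bibitem{LW} F. Lin, C. Wang, Energy identity of harmonic map flows from surfaces at finite singular time, Calc. Var. Partial Differential Equations 6 (1998).
\bibitem{MNS} F. C. Marques, A. Neves, A. Song, Equidistribution of minimal hypersurfaces for generic metrics, Invent. Math. 216 (2019).
\bibitem{Num} \emph{Numerical analysis of a Fourier-spectral thresholding scheme for the half-harmonic map heat flow}, arXiv:2612.06873.
\bibitem{Q} J. Qing, A remark on the finite time singularity of the heat flow for harmonic maps, Calc. Var. Partial Differential Equations 17 (2003).
\bibitem{QT} J. Qing, G. Tian, Bubbling of the heat flows for harmonic maps from surfaces, Comm. Pure Appl. Math. 50 (1997).
\bibitem{RSW} M. Rupflin, M. Struwe, C. Wright, Flowing to free boundary minimal surfaces, arXiv:2605.19574.
\bibitem{SU} J. Sacks, K. Uhlenbeck, The existence of minimal immersions of 2-spheres, Ann. of Math. 113 (1981).
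\bibitem{Sch} C. Scheven, Partial regularity for stationary harmonic maps at a free boundary, Math. Z. 253 (2006).
\bibitem{SWZ} Y. Sire, J. Wei, Y. Zheng, Infinite time blow-up for half-harmonic map flow from $\R$ into $\S^1$, Amer. J. Math. 143 (2021).
\bibitem{SWZ2} Y. Sire, J. Wei, Y. Zheng, Singularity formation in the harmonic map flow with free boundary, arXiv:1905.05937.
\bibitem{St1} M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, Comment. Math. Helv. 60 (1985).
\bibitem{St2} M. Struwe, Plateau flow or the heat flow for half-harmonic maps, Anal. PDE 17 (2024).
\bibitem{To} P. Topping, Winding behaviour of finite-time singularities of the harmonic map heat flow, Math. Z. 247 (2004).
\bibitem{WWZ} W. Wang, D. Wei, Z. Zhang, Energy identity for approximate harmonic maps from surfaces to general targets, J. Funct. Anal. 272 (2017).
\bibitem{We} J. Wettstein, Half-harmonic gradient flow: aspects of a non-local geometric PDE, arXiv:2112.08846.
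\end{thebibliography}

\end{document}
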